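# Compressed sensing off the grid without separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $O(r\log^8 n)$ uniformly random entries suffice to recover exactly, in polynomial time, every length-$n$ signal that is a sum of $r$ undamped or mildly damped sinusoids. Nothing is assumed about frequency separation, incoherence, phases or dynamic range, and one sample set works for all signals. Recovery is achieved by a convex program. It is also achieved by a hard thresholding algorithm that converges linearly from zero, costs $nr^2\,\mathrm{polylog}\,n$ operations per round, and is stable under noise in a tapered norm. The main new fact is that a fixed double-exponential taper makes every such signal sparse on the ordinary Fourier grid, up to a polynomially small relative error.

## 1. Introduction

A spectrally sparse signal of order $r$ has the form

$$x_t=\sum_{j=1}^r d_j\,e^{(\mathrm i\theta_j-\tau_j)t},\qquad d_j\in\mathbb C,\quad \theta_j,\tau_j\in\mathbb R, \tag{1}$$

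where $t$ runs over $n$ consecutive integers. The problem is to recover $x$ from $m$ uniformly random entries.

For undamped frequencies on the Fourier grid, compressed sensing recovers all such signals from $r\,\mathrm{polylog}\,n$ samples [14]. Off the grid, the known guarantees need further assumptions. In the table, $\mu$ is an incoherence parameter and $\kappa$ is the condition number of the Hankel matrix of $x$.

| Method | Samples | Assumptions | Near-linear time in $n$ |
|---|---|---|---|
| Atomic norm (Tang, Bhaskar, Shah, Recht [2]) | $r\log r\log n+\log^2n$ | separation about $4/n$, random phases, no damping | no |
| Hankel nuclear norm (Chen, Chi [3]) | $\mu r\log^4 n$ | incoherence | no |
| FIHT (Cai, Wang, Wei [1]) | $\mu\kappa^6r^2\log^2n$ | incoherence, resampling | yes |
| Projected gradient (Cai, Wang, Wei [4]) | $\mu^2\kappa^2r^2\log n$ | incoherence | yes |
| **This paper** | $r\log^8n$ | damping $O(1/n)$ | **yes** |

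Later fast methods [5, 6] also assume incoherence. The parameter $\mu$ of [1, 3] tends to infinity when two frequencies merge. Even when it is defined through singular subspaces it can be of order $r$, so the earlier bounds are at best quadratic in $r$ for general signals.

Three lines of work avoid separation.

- Xu et al. [7] treat observed entries. Their worst-case guarantee allows fewer than $(n+1)/(4r)$ entries to be *missing*.
- Cai et al. [8] and Wu et al. [9] replace observed entries by dense Gaussian measurements.
- Fourier interpolation, begun by Chen, Kane, Price and Song [10], was recently brought to nearly linear samples and time in $r$ by Cai, Chen, Shao and Wang [11]. There the algorithm chooses its sampling times, the output is an approximation, and the sample size grows with the accuracy.

To my knowledge, no polynomial-time method was known to recover all sums of $r$ sinusoids from $r\,\mathrm{polylog}\,n$ uniform samples. We give two such methods, one of which is fast.

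## 2. The result

Throughout, $C$ and $c$ denote positive absolute constants, and $n$ exceeds an absolute constant. Let $n=4N+1$, $K=2N+1$ and $1\le r\le N$. Signals are indexed by $|a|\le2N$, and $K\times K$ matrices by $|i|,|j|\le N$. We write $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ for the Euclidean or operator norm, the Frobenius norm and the nuclear norm.

**The taper.** Put $\Lambda=20r\log n$ and define $\ell$ by $\cosh(N/\ell)=\Lambda$. Then $cn/\log n\le\ell\le N$. Set

$$w(t)=e^{-\cosh(t/\ell)},\qquad (\mathcal Hz)_{ij}=w(i)\,w(j)\,z_{i+j},\qquad \omega_a^2=\sum_{i+j=a}w(i)^2w(j)^2 .$$

The tapered norm is $\|z\|_w=\|\mathcal Hz\|_F=(\sum_a\omega_a^2|z_a|^2)^{1/2}$. The map $\mathcal G=\mathcal H\operatorname{diag}(\omega)^{-1}$ is an isometry, and $\mathcal H^\dagger=\operatorname{diag}(\omega)^{-1}\mathcal G^*$ is a left inverse of $\mathcal H$.

**The samples.** As in [1], the indices $\Omega=(a_1,\dots,a_m)$ are independent and uniform. Let $R$ be the diagonal matrix whose $a$-th entry is $n/m$ times the multiplicity of $a$ in $\Omega$. We observe $y=x+\eta$ on $\Omega$ and measure the noise by

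$$\|\eta\|_\Omega^2=\frac nm\sum_{h=1}^m\omega_{a_h}^2|\eta_{a_h}|^2 .$$

For fixed $\eta$, this has expectation $\|\eta\|_w^2$.

**The algorithm.** For a set $S$ of frequencies from the grid $(2\pi/K)\mathbb Z$ modulo $2\pi$, let $P_S$ be the orthogonal projection onto the corresponding Fourier vectors in $\mathbb C^K$. Let $k=\min\{K,\lceil C_0r\log^3n\rceil\}$, where $C_0$ is the absolute constant of Lemma 1.

The inputs are the samples and bounds $\varepsilon_0\ge\|x\|_w$ and $\nu\ge\|\eta\|_\Omega$, with $\varepsilon_0>0$. Start from $Y=0$ and $\varepsilon=\varepsilon_0$. One **round** consists of three steps.

1. Let $Q_1$ and $Q_2$ project onto the left and right singular vectors of $Y$ whose singular values exceed $n^2\varepsilon$. During this round write $M^\perp=(I-Q_1)M(I-Q_2)$ for any matrix $M$.
2. Repeat $\lceil\log_2n\rceil$ times:
   - Set $z=\mathcal H^\dagger Y$ and $M=\mathcal H\big(z+R(y-z)\big)$.
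   - Choose a set $S$ of $k$ grid frequencies such that $\|P_{\{\xi\}}M^\perp\|_F\ge\frac12\|P_{\{\xi'\}}M^\perp\|_F$ whenever $\xi\in S$ and $\xi'\notin S$.
   - Set $Y=(M-M^\perp)+P_SM^\perp$.
3. Replace $\varepsilon$ by $\varepsilon/2+40\nu$.

The term $M-M^\perp$ is the tangent space projection used by FIHT [1]. The new term $P_SM^\perp$ keeps the heaviest Fourier rows of the part that FIHT discards.

**Theorem 1.** *Let $m\ge Cr\log^8n$. With probability at least $1-n^{-2}$ over $\Omega$, the following hold simultaneously for all signals (1) with $\max_j|\tau_j|\le1/n$.*

**(a)** *The signal $x$ is the unique solution of*
$$\min_z\|\mathcal Hz\|_*\quad\text{subject to}\quad z_a=x_a\ \ (a\in\Omega).$$

**(b)** *For every noise vector $\eta$, the estimate $x^{(j)}=\mathcal H^\dagger Y$ after $j$ rounds satisfies*
$$\|x^{(j)}-x\|_w\le2^{-j}\varepsilon_0+80\nu .$$

**(c)** *Without noise, and for $x\neq0$, one may take $\nu=0$ and $\varepsilon_0=2\|Rx\|_w$. Then $O(r\log n+\log(1/\delta))$ rounds give $\|x^{(j)}-x\|\le\delta\|x\|$.*

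*Round $j$ can be carried out in $nr^2\log^{O(1)}(n+j)$ arithmetic operations, by a randomized implementation whose total failure probability is at most $n^{-2}$.*

The sample bound is optimal up to the logarithmic factor. Indeed, some nonzero combination of $2r$ fixed sinusoids vanishes on any given set of fewer than $2r$ points. Once $x$ is known exactly, Prony's method gives its frequencies. Section 8 covers other lengths and stronger damping, and shows that the noise bound in (b) is impossible in the untapered norm.

## 3. The taper puts every signal on the grid

Fix $\xi_j=\theta_j+\mathrm i\tau_j$ with $|\tau_j|\le1/n$, for $j=1,\dots,r$. Let $\mathcal V\subset\mathbb C^K$ be the space of vectors $wf=(w(t)f(t))_{|t|\le N}$, where $f(t)=\sum_jd_je^{\mathrm i\xi_jt}$.

**Lemma 1.** *If $C_0$ is large enough, there is a set $\Sigma$ of $k$ grid frequencies such that*
$$\|(I-P_\Sigma)v\|\le n^{-5}\|v\|\qquad\text{for all }v\in\mathcal V.$$

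When frequencies cluster, the $d_j$ can be arbitrarily large compared with $\|v\|$, so the terms cannot be estimated one at a time. We use Hermite's interpolation formula instead. Double-exponential weights are familiar from quadrature [15]. What matters here is that $w$ decays very fast throughout a complex strip.

*Proof.* For an angle $\theta$, let $|\theta|$ denote its distance to $2\pi\mathbb Z$. Call a grid frequency $\xi$ *good* if

$$\sum_{j=1}^r\frac1{|\theta_j-\xi|}\le\frac{\ell}{400\log n}. \tag{2}$$

At most $2r$ grid points lie at distance less than $2\pi/K$ from some $\theta_j$. Summed over the other grid points, the left side of (2) is at most $CrK\log n$. So at most $2r+Cr(K/\ell)\log^2n\le C_0r\log^3n$ grid points are not good. Let $\Sigma$ contain them all.

By Parseval's identity, it suffices to prove for good $\xi$ that

$$\Big|\sum_{|t|\le N}w(t)f(t)e^{-\mathrm i\xi t}\Big|\le n^{-5}\|wf\|. \tag{3}$$

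After modulating $f$, we may assume $\xi=0$. The sum in (3) is then $\sum_jd_jW(\xi_j)$, where $W(\zeta)=\sum_{|t|\le N}w(t)e^{\mathrm i\zeta t}$.

*Step 1: decay of $W$.* Let $\zeta=\theta+\mathrm i\sigma$ with $|\sigma|\le1/\ell$. In $\int_{\mathbb R}w(t)e^{\mathrm i\zeta t}dt$, shift the line of integration by $\pm\mathrm i\ell$, with the sign of $\operatorname{Re}\zeta$. Since $\operatorname{Re}\cosh(u\pm\mathrm i)\ge\frac12\cosh u$, the integral has modulus at most $C\ell e^{-\ell|\operatorname{Re}\zeta|}$. Poisson summation then bounds the sum over all $t\in\mathbb Z$ by $C\ell e^{-\ell|\theta|}$.

The terms with $|t|>N$ contribute at most
$$4\ell\int_{N/\ell}^\infty\cosh u\;e^{-\cosh u}\,du\le8\ell e^{-\Lambda}.$$
Therefore

$$|W(\zeta)|\le Cn\big(e^{-\ell|\theta|}+n^{-20r}\big). \tag{4}$$

*Step 2: a short annihilating filter.* Let $q_j=\lfloor\pi/|\theta_j|\rfloor$. Then $q_j|\theta_j|\in[\pi/2,\pi]$, so $\cos (q_j\theta_j)\le0$. By (2), $q:=\sum_jq_j\le\ell/(100\log n)$. Define

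$$A_j(\zeta)=\frac{\cos\big(q_j(\zeta-\mathrm i\tau_j)\big)-\cos(q_j\theta_j)}{1-\cos(q_j\theta_j)},\qquad A(\zeta)=\prod_jA_j(\zeta)=\sum_{|h|\le q}\alpha_he^{\mathrm ih\zeta}.$$

Then $A(\xi_j)=0$ for every $j$. The Fourier coefficients of $A_j$ are nonnegative and sum to at most $\cosh(q_j\tau_j)\le e^{q_j/\ell}$. Hence $\sum_h|\alpha_h|\le e^{q/\ell}\le2$.

Let $\theta_*=20(\log n)/\ell$. Let $\Gamma$ be the positively oriented boundary of the rectangle
$$\theta_*\le\operatorname{Re}\zeta\le2\pi-\theta_*,\qquad|\operatorname{Im}\zeta|\le1/\ell .$$
By (2), and since $|\tau_j|\le1/(2\ell)$, each $\xi_j$ has exactly one representative modulo $2\pi$ inside $\Gamma$. We bound $A_j$ from below at a point $\zeta=\theta+\mathrm i\sigma$ of $\Gamma$.

- Suppose $q_j|\theta|\le1/4$. This always holds on the vertical sides. We have $|\sigma-\tau_j|\le2/\ell\le|\theta|$, and $|1-\cos u|\le|u|^2$ for complex $|u|\le1$. Thus $|1-A_j(\zeta)|\le2q_j^2|\theta|^2\le q_j|\theta|/2$, which gives $|A_j(\zeta)|\ge e^{-q_j|\theta|}$.
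- Suppose $q_j|\theta|>1/4$. Then $\zeta$ is on a horizontal side, so $|\sigma-\tau_j|\ge1/(2\ell)\ge2/n$. Write the difference of cosines as a product of two sines and use $|\sin u|\ge|\operatorname{Im}u|$. This gives $|A_j(\zeta)|\ge n^{-2}$.

In both cases $|A_j(\zeta)|\ge\max\{e^{-8q_j|\theta|\log n},\,n^{-2}\}$. Hence $|A(\zeta)|\ge\max\{e^{-\ell|\theta|/2},\,n^{-2r}\}$ on $\Gamma$. Together with (4) and $|\theta|\ge\theta_*$, this yields

$$|W/A|\le Cn^{-9}\quad\text{on }\Gamma. \tag{5}$$

*Step 3: interpolation.* Define

$$\psi(\beta)=\frac1{2\pi}\oint_\Gamma\frac{W(\zeta)}{A(\zeta)}\cdot\frac{A(\zeta)-A(\beta)}{1-e^{\mathrm i(\beta-\zeta)}}\,d\zeta .$$

At $\beta=\xi_j$ the integrand reduces to $W(\zeta)/(1-e^{\mathrm i(\xi_j-\zeta)})$. The residue theorem gives $\psi(\xi_j)=W(\xi_j)$.

For $|h|\le q$, the quotient $(e^{\mathrm ih\zeta}-e^{\mathrm ih\beta})/(1-e^{\mathrm i(\beta-\zeta)})$ is a finite geometric sum. As a function of $\beta$, it is a trigonometric polynomial of degree at most $q$ with $|h|$ terms. Each coefficient has modulus at most $e^{q/\ell}\le2$. So (5) gives
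$$\psi(\beta)=\sum_{|h|\le q}\psi_he^{\mathrm ih\beta},\qquad\sum_h|\psi_h|\le Cqn^{-9}\le Cn^{-8}.$$

It follows that
$$\sum_jd_jW(\xi_j)=\sum_jd_j\psi(\xi_j)=\sum_{|h|\le q}\psi_hf(h).$$
For $|h|\le q\le\ell$ we have $w(h)\ge1/5$, so $|f(h)|\le5\|wf\|$. This proves (3). ∎

Put $\rho=4k/K$. Call an orthogonal projection on $\mathbb C^K$ **flat** if all its diagonal entries are at most $\rho$. Every $P_S$ with $|S|\le k$ is flat. Moreover, for any orthogonal projection $P$,

$$\|(I-P_\Sigma)P\|\le2n^{-2}\quad\Longrightarrow\quad P\text{ is flat}, \tag{6}$$

because each column of $P$ then has norm at most $\sqrt{k/K}+2n^{-2}\le\sqrt\rho$.

In particular, the projection $P_0$ onto $\mathcal V$ is flat. The matrix $X=\mathcal Hx$ is symmetric and has its columns in $\mathcal V$, so $X=P_0XP_0^T$. Thus incoherence, which earlier work assumes, holds automatically after tapering.

## 4. Localizing the tapered operator

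The taper varies over many orders of magnitude. On a short range of anti-diagonals, however, dividing $w$ by an exponential turns it into a bump, and this division only rescales each anti-diagonal.

**Lemma 2.** *The indices $|a|\le2N$ can be partitioned into intervals $J$, with numbers $b_J>0$ and functions $v_J:\{-N,\dots,N\}\to[0,1]$, so that:*

1. *If $i+j=a\in J$, then $w(i)w(j)/\omega_a=\phi_a\,v_J(i)\,v_J(j)$, where $0<\phi_a\le Cb_J^{-1/2}$.*
2. *$\sum_tv_J(t)\le Cb_J$ for each $J$.*
3. *$\sum_Jv_J(t)^2\le C\log n$ for each $t$.*

*Proof.* Let $\varphi(t)=\cosh(t/\ell)$. For real $|p|\le N$, put
$$b(p)=\min\Big\{\varphi''(p)^{-1/2},\ \tfrac12(N+1-|p|)\Big\}.$$
Since $\ell^{-2}\le\varphi''(p)\le\Lambda/\ell^2\le1$, we have $\frac12\le b(p)\le\ell$.

Start at $p=-N$ and repeatedly replace $p$ by $p+b(p)$, stopping once $p>N$. To each point $p\le N$ so obtained, attach $b=b_J=b(p)$, the interval $J=\{a:p\le a/2<p+b\}$, and the convex function
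$$g(t)=\varphi(t)-\varphi(p)-\varphi'(p)(t-p)\ge0 .$$
Row $t$ meets anti-diagonal $a$ exactly when $|t-a/2|\le N-|a|/2$. Set $v_J(t)=e^{-g(t)}$ if this holds for some $a\in J$, and $v_J(t)=0$ otherwise.

*Property 1.* On anti-diagonal $a\in J$, the ratio of $w(i)w(j)$ to $v_J(i)v_J(j)$ is constant. So the identity holds with $\phi_a^{-2}=\sum_{i+j=a}v_J(i)^2v_J(j)^2$.

Since $|(\log\varphi'')'|\le1/\ell$, Taylor's theorem gives $g(t)\le2e^2$ for $|t-p|\le2b$. Also $N-|a|/2\ge N-|p|-b\ge b-1$. Hence the anti-diagonal has at least $b/2$ entries with $|i-a/2|\le b$; when $b<2$, its middle entry suffices. For these entries both $i$ and $j$ are within $2b$ of $p$. Therefore $\phi_a^{-2}\ge cb$.

*Properties 2 and 3.* We claim that

$$v_J(t)\le2e^{-|t-p|/(6b)}. \tag{7}$$

This is trivial for $|t-p|\le4b$. If $b=\frac12(N+1-|p|)$, then $v_J$ vanishes outside that range. Otherwise $b=\varphi''(p)^{-1/2}$, and Taylor's theorem gives $g(p\pm b)\ge1/(2e)>1/6$. Convexity then gives $g(t)\ge|t-p|/(6b)$ for $|t-p|\ge b$. This proves (7), and property 2 follows.

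The chosen points $p$ with $b(p)\in[B,2B)$ are $B$-separated. By (7), they contribute at most $C$ to the sum in property 3. There are $O(\log n)$ dyadic values of $B$. ∎

Write $D_J=\operatorname{diag}(v_J)$.

## 5. Sampling

For a vector $u_a=\sum_{h=0}^{n-1}c_he^{2\pi\mathrm iha/n}$, define $\|u\|_{\mathbb A}=\sum_h|c_h|$. Let $(\mathcal SE)_a=\sum_{i+j=a}E_{ij}$. Then

$$\|\mathcal SE\|_{\mathbb A}\le\|E\|_* . \tag{8}$$

For $E=uv^T$, the vector $\mathcal SE$ is the convolution of $u$ and $v$, and (8) follows from Cauchy–Schwarz and Parseval. The singular value decomposition gives the general case.

We use one external result about random sampling.

**Theorem** (Brugiapaglia, Dirksen, Jung, Rauhut [12, Theorem 1.1]). *There are absolute constants $\delta_0,c_0,c_1>0$ with the following property. Let $g_1,\dots,g_m$ be independent copies of a random vector $g\in\mathbb C^n$ with $\|g\|_\infty\le1$. Let $T\subset\{f:\|f\|_1\le\sqrt s\}$, $0<\delta<\delta_0$, and $m\ge c_0\delta^{-2}s\log(en)\log^2(s/\delta)$. Then, with probability at least $1-2e^{-\delta^2m/s}$,*
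$$\sup_{f\in T}\Big|\frac1m\sum_h|\langle f,g_h\rangle|^2-\mathbb E|\langle f,g\rangle|^2\Big|\le c_1\delta\Big(1+\sup_{f\in T}\mathbb E|\langle f,g\rangle|^2\Big).$$

Fix a function $\chi$ with $0\le\chi\le1$. Apply the theorem to the vector of Fourier characters at a random index $a$, multiplied by $\chi_a$. Take $T=\{f:\|f\|_1\le\sqrt s,\ \mathbb E|\langle f,g\rangle|^2\le1\}$ and a small constant $\delta$.

By homogeneity we obtain the following. If $s\ge2$ and $m\ge Cs\log n\log^2s$, then with probability at least $1-2e^{-cm/s}$, every $u\in\mathbb C^n$ satisfies

$$\Big|\frac1m\sum_h|\chi_{a_h}u_{a_h}|^2-\mathbb E|\chi_au_a|^2\Big|\le\frac1{80}\Big(\mathbb E|\chi_au_a|^2+\frac{\|u\|_{\mathbb A}^2}s\Big). \tag{9}$$

Take $s=C_1\rho n\log^2n=O(r\log^5n)$, with $C_1$ a large constant. The hypothesis $m\ge Cr\log^8n$ then suffices for (9). For each $J$, use the function $\chi$ that equals $\phi/\max_J\phi$ on $J$ and vanishes elsewhere. There are at most $n$ intervals, so (9) holds for all of them with probability at least $1-n^{-2}$. **We work on this event in Sections 5–7.** It does not depend on the signal.

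For a matrix $E$, let $e=\mathcal G^*E$, and let $e_J$ be $e$ with the entries outside $J$ set to zero. By Lemma 2, $e_a=\phi_a\,\mathcal S(D_JED_J)_a$ for $a\in J$. So (8) and (9) give

$$|\langle(R-I)e_J,e_J\rangle|\le\frac1{80}\|e_J\|^2+\frac{Cn}{s\,b_J}\|D_JED_J\|_*^2 . \tag{10}$$

Call a matrix an **atom** if it equals $PA$ or $AP$, with $P$ flat and $\|A\|_F\le1$. Let $\mathcal B=\mathcal G(I-R)\mathcal G^*$, a self-adjoint operator on matrices.

**Lemma 3.**

1. *For all atoms $E_1,E_2$, we have $|\langle\mathcal BE_1,E_2\rangle|\le1/20$.*
2. *If $z$ vanishes on $\Omega$ and $P$ is flat, then $\|P\,\mathcal Hz\|_*\le\frac14\|\mathcal Hz\|_*$.*

*Proof.* (1) For an atom $E=PA$, property 2 of Lemma 2 gives
$$\|D_JED_J\|_*^2\le\|D_JP\|_F^2\,\|AD_J\|_F^2\le C\rho b_J\|AD_J\|_F^2 .$$
Property 3 then gives $\sum_Jb_J^{-1}\|D_JED_J\|_*^2\le C\rho\log n$. The same holds for $E=AP$. It therefore holds, with a larger constant, for $E=E_1\pm E_2$.

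Summing (10) over $J$ for these last two matrices yields
$$|\langle\mathcal BE,E\rangle|\le\frac4{80}+\frac{C\rho n\log n}s\le\frac1{10}.$$
Polarization gives $\operatorname{Re}\langle\mathcal BE_1,E_2\rangle\le1/20$. The set of atoms is invariant under multiplication by unit scalars, so (1) follows.

(2) Let $Z=\mathcal Hz$ and $e=\mathcal G^*Z$. Then $e_a=\omega_az_a$ and $Z=\sum_J\mathcal Ge_J$. Since $Re_J=0$, inequality (10) gives
$$\|e_J\|\le C\sqrt{n/(sb_J)}\;\|D_JZD_J\|_* .$$

Write $\mathcal Ge_J=D_J^{1/2}Z'$, where $Z'_{ij}=v_J(i)^{1/2}v_J(j)\,\phi_{i+j}\,(e_J)_{i+j}$. Properties 1 and 2 give $\|Z'\|_F\le C\|e_J\|$ and $\|PD_J^{1/2}\|_F^2\le C\rho b_J$. Hence
$$\|P\,\mathcal Ge_J\|_*\le C\sqrt{\rho n/s}\;\|D_JZD_J\|_* .$$

For unit vectors $u,v$, property 3 and Cauchy–Schwarz give $\sum_J\|D_Ju\|\|D_Jv\|\le C\log n$. By the singular value decomposition, $\sum_J\|D_JZD_J\|_*\le C\log n\,\|Z\|_*$. Thus $\|PZ\|_*\le CC_1^{-1/2}\|Z\|_*$, which proves (2) when $C_1$ is large. ∎

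## 6. Proof of Theorem 1(a)

We use the standard null space argument for nuclear norm minimization (compare [16]). Let $z\ne0$ vanish on $\Omega$. Put $Z=\mathcal Hz\ne0$, $X=\mathcal Hx$ and $P=P_0$. Since $Z$ is symmetric, $\|ZP^T\|_*=\|PZ\|_*$.

Deleting the off-diagonal blocks of a matrix does not increase its nuclear norm. Therefore

$$\begin{aligned}\|X+Z\|_*&\ge\|X+PZP^T\|_*+\|(I-P)Z(I-P^T)\|_*\\&\ge\big(\|X\|_*-\|PZ\|_*\big)+\big(\|Z\|_*-2\|PZ\|_*\big)\\&\ge\|X\|_*+\tfrac14\|Z\|_*,\end{aligned}$$

where the last step is Lemma 3(2). So $x$ is the unique minimizer. ∎

## 7. Analysis of the algorithm

Lemma 1 gives sparsity only up to a relative error $n^{-5}$. To converge to the exact signal, we need an error that is small relative to the *current accuracy* $\varepsilon$. A Schur complement provides this.

**Lemma 4.** *Suppose $\|Y-X\|_F\le\varepsilon$ at the start of a round. Then $Q_1$ and $Q_2$ are flat and have rank at most $r$. Moreover,*
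$$\gamma:=\|(I-P_\Sigma)X^\perp\|_F\le3\varepsilon/n^2 .$$

*Proof.* The rank bound follows from $\sigma_{r+1}(Y)\le\varepsilon$.

Let $U$ and $V$ contain the selected singular vectors, so that $YV=U\Delta$ with $\Delta$ diagonal and $\|\Delta^{-1}\|\le1/(n^2\varepsilon)$. Then $(I-P_0)U=(I-P_0)(Y-X)V\Delta^{-1}$ has norm at most $n^{-2}$. By Lemma 1 and (6), $Q_1$ is flat. The same argument for $Y^T$ shows that $Q_2^T$, and hence $Q_2$, is flat.

The singular values of $U^*XV$ are at least $(n^2-1)\varepsilon$. Define
$$X'=X-XV(U^*XV)^{-1}U^*X,$$
with $X'=X$ if no singular vector was selected. The columns of $X'$ lie in $\mathcal V$. Also $U^*X'=0$ and $X'V=0$, so $X'=(X')^\perp$. Consequently
$$X^\perp-X'=(I-Q_1)XV\,(U^*XV)^{-1}\,U^*X(I-Q_2).$$

In the two outer factors we may replace $X$ by $X-Y$, since $(I-Q_1)YV=0$ and $U^*Y(I-Q_2)=0$. This gives $\|X^\perp-X'\|_F\le2\varepsilon/n^2$.

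Finally, $\|X^\perp\|_F\le\|Y^\perp\|_F+\varepsilon\le(\sqrt K\,n^2+1)\varepsilon$, so $\|X'\|_F\le n^3\varepsilon$. Lemma 1, applied to the columns of $X'$, gives $\|(I-P_\Sigma)X'\|_F\le\varepsilon/n^2$. Adding the two bounds proves the lemma. ∎

**Proof of Theorem 1(b).** Let $|\cdot|_\flat$ be the norm whose unit ball is the convex hull of the atoms. Writing $E=\sum_\xi P_{\{\xi\}}E$ shows that

$$\|E\|_F\le|E|_\flat\le\sqrt K\,\|E\|_F . \tag{11}$$

We show that each round preserves the inequality $\|Y-X\|_F\le\varepsilon$, which holds initially.

Consider one pass of step 2, taking $Y$ to $Y'$. Put
$$Z=M-X=\mathcal B(Y-X)+\mathcal HR\eta .$$
For an atom $E$, Lemma 3(1) gives $\langle R\mathcal G^*E,\mathcal G^*E\rangle\le21/20$. Cauchy–Schwarz then gives $|\langle\mathcal HR\eta,E\rangle|\le2\nu$. Using Lemma 3(1) again, we obtain for every flat $P$

$$\max\{\|PZ\|_F,\ \|ZP\|_F\}\le\lambda:=\tfrac1{20}|Y-X|_\flat+2\nu .$$

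Since $Z^\perp=(Z-Q_1Z)(I-Q_2)$ and $Q_1$ is flat, we also have $\|PZ^\perp\|_F\le2\lambda$ for every flat $P$.

The update rule gives
$$Y'-X=(Z-Z^\perp)+P_SZ^\perp-P_{\Sigma\setminus S}X^\perp-(I-P_{S\cup\Sigma})X^\perp .$$
We bound the four terms in the norm $|\cdot|_\flat$.

- The first equals $Q_1Z+(I-Q_1)ZQ_2$, so it contributes at most $2\lambda$.
- The second contributes at most $2\lambda$.
- The third contributes at most its Frobenius norm. Since $|\Sigma\setminus S|=|S\setminus\Sigma|$, the choice of $S$ gives
$$\|P_{\Sigma\setminus S}X^\perp\|_F\le\|P_{\Sigma\setminus S}M^\perp\|_F+2\lambda\le2\|P_{S\setminus\Sigma}M^\perp\|_F+2\lambda\le6\lambda+2\gamma .$$
- The fourth contributes at most $\sqrt K\gamma$, by (11).

Adding these and using Lemma 4,
$$|Y'-X|_\flat\le10\lambda+\varepsilon/n=\tfrac12|Y-X|_\flat+20\nu+\varepsilon/n .$$

At the start of the round, $|Y-X|_\flat\le\sqrt K\varepsilon$. After $\lceil\log_2n\rceil$ passes we therefore have
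$$\|Y-X\|_F\le\frac{\sqrt K+2}{n}\,\varepsilon+40\nu\le\frac\varepsilon2+40\nu .$$
This is the new value of $\varepsilon$. After $j$ rounds, $\varepsilon\le2^{-j}\varepsilon_0+80\nu$. Since $\|\mathcal H^\dagger Y-x\|_w\le\|Y-X\|_F$, part (b) follows. ∎

**Proof of Theorem 1(c).** The matrix $X/\|X\|_F$ is an atom, so
$$\langle\mathcal HRx,X\rangle=\|X\|_F^2-\langle\mathcal BX,X\rangle\ge\tfrac{19}{20}\|X\|_F^2 .$$
Together with $\|R\|\le n$, this gives $\|x\|_w\le2\|Rx\|_w\le2n\|x\|_w$. Since $e^{-2\Lambda}\le\omega_a\le\sqrt n$, part (b) yields
$$\|x^{(j)}-x\|\le2^{1-j}\,n^{40r+3/2}\,\|x\|,$$
which proves (c). ∎

**Cost.** We count exact arithmetic operations and charge the usual cubic cost for a dense singular value decomposition.

The matrix $Y$ has rank at most $2r+k$ and is stored in factored form, so step 1 costs $O(nk^2)$. As in [1], computing $\mathcal H^\dagger Y$ takes $O(k)$ fast convolutions. The matrix $M$ is a diagonally scaled Hankel matrix. Hence $M$, $M^\perp$ and their adjoints can be applied to a vector in $O(n\log n+nr)$ operations.

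To choose $S$ in round $j$, multiply $M^\perp$ by $C\log(n+j)$ fresh complex Gaussian vectors and take Fourier transforms. By the chi-square tail bound, this estimates all the numbers $\|P_{\{\xi\}}M^\perp\|_F$ within a factor $\sqrt2$, except with probability $(n+j)^{-5}$. The $k$ largest estimates give an admissible $S$. Forming the new $Y$ takes $O(k)$ further products.

The total is $nr^2\log^{O(1)}(n+j)$ operations per round, and the failure probabilities sum to at most $n^{-2}$. This completes the proof of Theorem 1. ∎

## 8. Complements

**Other lengths and stronger damping.** Let $n$ be arbitrary and suppose $|\tau_j|\le\beta/n$, with $\beta\ge1$. Then $m\ge C\beta r\log^8n$ uniform samples suffice for exact recovery.

To see this, cover the indices by $O(\beta)$ windows whose length is the largest integer $n'\le n/\beta$ with $n'\equiv1\pmod4$. By Chernoff's bound, with high probability each window receives a large multiple of $r\log^8n$ samples. Given their number, these samples are independent and uniform in the window. Apply Theorem 1 in each window. The failure probability $2e^{-cm/s}$ in (9) permits the union bound. If $n/\beta=O(r)$, every entry is observed with high probability and there is nothing to prove.

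**Stability in the centre.** Suppose $|\eta_a|\le\sigma$ on $\Omega$. Lemma 3(1), applied to the constant signal, gives $\|\eta\|_\Omega^2\le2\sigma^2\sum_a\omega_a^2\le C\sigma^2\ell^2$. So we may take $\nu=C\sigma\ell$. Also $\omega_a^2\ge c\ell$ for $|a|\le\ell$. The limiting root mean square error on these central entries is therefore $O(\sigma)$, whatever the frequencies are.

**Stability at the ends is impossible.** Let $m\le n/2$. With probability at least $1/2$, the first $\lfloor n/(2m)\rfloor$ entries are all unobserved. Consider the Chebyshev polynomial of degree $r-1$ for the remaining interval. It is bounded by $1$ on $\Omega$, while its modulus at the first entry is at least
$$\tfrac12\big(1+m^{-1/2}\big)^{r-1}.$$
Polynomials of degree less than $r$ are limits of undamped signals of order $r$. Hence every method amplifies bounded noise by at least $ce^{cr/\sqrt m}$ at that entry, in the worst case. This is the phenomenon studied in [17].

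Thus any guarantee with polynomial noise amplification on all entries requires $m$ to be nearly quadratic in $r$, or comparable to $n$. The taper is what allows Theorem 1 to pass this barrier.

**Higher dimensions with a chosen sampling density.** If the density may be chosen, (8) and (9) also give a guarantee for plain iterative hard thresholding, for which [1] had only numerical evidence.

Let $H$ be the untapered multilevel Hankel lifting of a $d$-dimensional array with $n$ entries, as in [1]. Let $n_a$ be the number of times entry $a$ appears in it, and put $\Theta=\sum_a1/n_a$. For the nearly square lifting, $\Theta\le(2+2\log n)^d$. Let $\mathcal T_r$ denote best rank-$r$ approximation.

**Theorem 2.** *Draw $m\ge Cr\Theta\log^3n$ independent indices with probabilities $\pi_a=1/(\Theta n_a)$. Let $R$ be diagonal, with $R_{aa}$ equal to the multiplicity of $a$ divided by $m\pi_a$. With probability at least $1-n^{-2}$, for every $x$ with $\operatorname{rank}Hx\le r$, the iteration*
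$$x^{(0)}=0,\qquad x^{(j+1)}=H^\dagger\mathcal T_rH\big(x^{(j)}+R(x-x^{(j)})\big)$$
*satisfies $\|H(x^{(j)}-x)\|_F\le2^{-j}\|Hx\|_F$.*

*Proof.* Inequalities (8) and (9) hold in $d$ dimensions with the same proofs, and (9) holds for any sampling distribution. Use $\chi=1$ and $s=4r\Theta$.

Let $\mathcal B=H(I-R)H^\dagger$, which is self-adjoint. For $E$ of rank at most $4r$, put $u=H^*E$. Then
$$\Theta\,\mathbb E|u_a|^2=\sum_a|u_a|^2/n_a\le\|E\|_F^2,\qquad\|u\|_{\mathbb A}^2\le4r\|E\|_F^2 .$$
So (9) gives
$$|\langle\mathcal BE,E\rangle|=\Theta\,\Big|\mathbb E|u_a|^2-\frac1m\sum_h|u_{a_h}|^2\Big|\le\tfrac1{40}\|E\|_F^2 .$$
By polarization, $|\langle\mathcal BE,E'\rangle|\le\frac1{40}\|E\|_F\|E'\|_F$ when both ranks are at most $2r$.

The rest is the usual hard thresholding argument [13]. Let $E_j$ be the $j$-th rank-$r$ matrix iterate minus $Hx$, with $E_0=-Hx$. Then $Hx+E_{j+1}$ is a best rank-$r$ approximation to $Hx+\mathcal BE_j$, so $\|E_{j+1}-\mathcal BE_j\|_F\le\|\mathcal BE_j\|_F$. Hence
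$$\|E_{j+1}\|_F^2\le2\operatorname{Re}\langle\mathcal BE_j,E_{j+1}\rangle\le\tfrac1{20}\|E_j\|_F\|E_{j+1}\|_F .$$
Finally, $\|H(x^{(j)}-x)\|_F\le\|E_j\|_F$. ∎

Theorem 2 allows arbitrary damping. For undamped one-dimensional signals, norm preservation under a similar density was proved in [11]. The analogue of Theorem 1 for *uniform* sampling in dimension two or more is not proved here. The constants and logarithmic exponents have not been optimized.
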